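\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PO}{PO}
\def\R{\mathbb R}
\def\T{\mathcal T}
\def\Rep{\mathcal R}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\Fl{\mathcal F}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Maximal and positive representations fibre over Teichm\"uller space]{On Moduli Spaces of Maximal and Positive Representations:\\ Fibration over Teichm\"uller Space and Outitude in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

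\begin{abstract}
We prove that the moduli space of maximal representations of a closed surface group into any simple Hermitian Lie group is a mapping class group equivariant fibre bundle over Teichm\"uller space. The same holds for positive representations into $\PO(p,q)$ and into the other classical groups. Such bundles were known in rank two, where they come from a uniqueness theorem for minimal surfaces that is false in higher rank.

The projection sends a representation to the hyperbolic structure in which its geodesic current is shortest. The proof rests on a quantitative higher rank form of Kerckhoff's monotonicity of angles under twisting. For surfaces with boundary we obtain an outitude, and with it an invariant decomposition of moduli space indexed by the ideal cell decompositions of the surface.
\end{abstract}

\maketitle

\section{Introduction}

Penner~\cite{Pen} decomposed the decorated Teichm\"uller space of a punctured surface into cells, one for each ideal cell decomposition of the surface. Haraway, L\"owe, Tate and Tillmann~\cite{HLTT} did the same for convex projective structures, by means of a function on edges that they call \emph{outitude}, and asked for a version that applies to other Lie groups and their higher Teichm\"uller spaces. This is a combinatorial form of an older problem, raised by Labourie~\cite{Lab08} and discussed by Burger, Iozzi and Wienhard~\cite[\S8.2.2]{BIW14}. Is a higher Teichm\"uller space a bundle over classical Teichm\"uller space, in a way that respects the mapping class group?

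For closed surfaces and groups of rank two, the answer comes from minimal surfaces. A Hitchin or maximal representation then preserves exactly one minimal surface in the symmetric space, and one projects to its conformal structure. This is due to Loftin~\cite{Lof}, Labourie~\cite{Lab07,Lab17}, Alessandrini and Collier~\cite{AC}, and Collier, Tholozan and Toulisse~\cite{CTT}. Uniqueness fails from rank three on, as shown by Markovi\'c~\cite{Mar} for maximal representations and by Sagman and Smillie~\cite{SS} for Hitchin representations.

Our main result, Theorem~\ref{thm:main}, is that the bundle exists nonetheless. \emph{For a closed surface $S$ of genus at least two and any simple Hermitian Lie group, the moduli space of maximal representations is a fibre bundle over the Teichm\"uller space $\T(S)$, with a canonical $\Mod(S)$--equivariant projection. The same is true for positive representations into $\PO(p,q)$ and for Hitchin representations into the classical groups.} These cases include all positive structures, in the sense of Guichard and Wienhard~\cite{GW}, on classical groups. In each of them the quotient by $\Mod(S)$ is an orbifold bundle over Riemann's moduli space. Our main interest is in the first two families. Their moduli spaces are in general singular and not contractible, and some components contain no Fuchsian representation.

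The projection is not new. Martone and Zhang~\cite{MZ} attach a geodesic current to a representation with positive cross ratio. Extending work of Kerckhoff and Wolpert, Hensel and Sapir~\cite{HS} show that a filling current is shortest in exactly one hyperbolic structure. Following a remark of Burger, they note that this gives equivariant surjections from higher Teichm\"uller spaces to $\T(S)$. What we prove is that these surjections are locally trivial.

We move a representation from fibre to fibre with Goldman's twist flows~\cite{Gol}. Since the fibres are not compact, this needs a lower bound for the effect of a twist that persists as the representation degenerates. Kerckhoff~\cite{Ker83} observed that twisting a hyperbolic surface turns all geodesics crossing the twisting curve in the same direction. In \S\ref{sec:cos} we show that the higher rank analogue of the cosine of a crossing angle is monotone and, crucially, that its oscillation controls the geodesic current. Related convexity results along twist flows are due to Bridgeman and Labourie~\cite{BL}. In \S\ref{sec:proj} we derive a bound that is uniform in both the representation and the twisting curve. In \S\ref{sec:fib} we use it to construct a complete connection, in the spirit of Rabier's version~\cite{Rab} of Ehresmann's theorem.

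In \S\ref{sec:out} we return to the question of \cite{HLTT}. We extend the theorem to surfaces with boundary and define an outitude whose signs cut moduli space into pieces of the form cell $\times$ fibre. Unlike the outitude of \cite{HLTT}, it depends on the whole representation and not only on four flags.

Several problems are left open. We do not treat cusps, the Hitchin components of $F_4$, $E_6$, $E_7$, $E_8$, or the four further positive structures with restricted root system $F_4$. We also do not identify the fibres with moduli spaces of Higgs bundles, which would be the natural route to an invariant complex structure.

\section{Preliminaries}

We introduce the moduli spaces (\S\ref{ss:spaces}), list the facts about currents that we use (\S\ref{ss:currents}), and set up a calculus for twist flows that is valid at singular points (\S\ref{ss:twist}). Throughout, $S$ is a closed oriented surface of genus $g\ge2$, $\Gamma=\pi_1(S)$ and $\T=\T(S)$.

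\subsection{Higher Teichm\"uller spaces}\label{ss:spaces}

Let $G$ be a connected simple Lie group with trivial centre. We consider the following sets $\Rep\subset\Hom(\Gamma,G)$ and flag manifolds $\Fl$.
\begin{itemize}
\item[(H)] $G$ is Hermitian, $\Rep$ consists of the maximal representations, and $\Fl$ is the Shilov boundary.
\item[(O)] $G=\PO_0(p,q)$ with $3\le p\le q$, $\Rep$ consists of the positive representations, and $\Fl$ consists of the flags of isotropic subspaces of dimensions $1,\dots,p-1$.
\item[(L)] $G$ is $\PSL_n(\R)$ or one of its irreducible subgroups $\mathrm{PSp}_{2k}(\R)$, $\mathrm{SO}_0(k,k+1)$, $G_2$. Here $\Rep$ consists of the Hitchin representations and $\Fl$ is the full flag manifold.
\end{itemize}
The moduli space is $\X=\Rep/G$. In each case $\Rep$ is a union of components of $\Hom(\Gamma,G)$. Each $\rho\in\Rep$ is Anosov, and its boundary map $\partial\Gamma\to\Fl$ takes cyclically ordered tuples to positive tuples \cite{Lab06,FG,BILW,BIW10,BP,GLW}. Positivity of a tuple is invariant under cyclic permutation and reversal~\cite{GW}; we recall its meaning in \S\ref{sec:cos}. When $\rho$ is given, we identify points of $\partial\Gamma$ with their flags.

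We fix a representation $V$ of $G$ with an invariant symmetric form, and an equivariant assignment of an isotropic line $\R\hat x\subset V$ to each flag $x$. In case (H) take $\bigwedge^k\mathfrak u_x\subset\bigwedge^k\mathfrak g$, where $\mathfrak u_x$ is the nilradical of the stabiliser of $x$ and $k$ is its dimension. In case (O) take the square of the line of $x$ in $\mathrm{Sym}^2\R^{p,q}$. In case (L) take the product in $\mathfrak{sl}_n(\R)$ of the vector and the covector of $x$. Each $\rho\in\Rep$ is projective Anosov in $V$. Let $\ell_\rho(\beta)$ be twice the logarithm of the spectral radius of $\rho(\beta)$ on $V$, and put
\[
K(x,y)=|\ip{\hat x}{\hat y}|,\qquad
[x_0,x_1;y_0,y_1]=\log\frac{K(x_0,y_1)K(x_1,y_0)}{K(x_0,y_0)K(x_1,y_1)} .
\]

A pair of transverse flags $a,b$ determines a grading element $H_{ab}\in\mathfrak g$. It lies in the split centre of the common stabiliser, and the simple restricted roots occurring in $\mathfrak u_b$ take the value $1$ on it. It depends equivariantly and analytically on $(a,b)$, and $H_{ba}=-H_{ab}$.

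\subsection{Geodesic currents}\label{ss:currents}

We use Bonahon's theory~\cite{Bon}. Weighted closed curves are dense in the space of currents, and the intersection form $i$ is continuous. Each $X\in\T$ has a Liouville current $L_X$, equal to $dx\,dy/(x-y)^2$ in the upper half-plane, and $\ell_X(\mu)=i(\mu,L_X)$ extends hyperbolic length. The map $X\mapsto L_X$ is proper, and so is $\mu\mapsto\ell_X(\mu)$. We need three more facts.
\begin{itemize}
\item[(T1)] The function $X\mapsto\ell_X(\mu)$ is smooth, and its derivatives depend continuously on $(X,\mu)$. Indeed it is the integral against $\mu$ of a H\"older function that depends analytically on $X$ \cite[\S6]{BCLS}.
\item[(T2)] If $\mu\ne0$, any critical point of this function is nondegenerate and is the unique minimum. Indeed, Wolf~\cite{Wolf12} bounds the Weil--Petersson Hessian of the length of any closed geodesic, in the direction of a quadratic differential $\varphi$, from below by a universal positive multiple of the integral of $\|\varphi\|^2$ along the geodesic. By (T1) the bound passes to currents. It is positive because $\varphi$ has finitely many zeros, and $\T$ is geodesically convex~\cite{Wol}.
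\item[(T3)] Let $\tau_\lambda(X)$ be the infinitesimal left earthquake along a measured lamination $\lambda$. It is continuous in $(\lambda,X)$ and homogeneous in $\lambda$, and every vector in $T_X\T$ is of this form~\cite{Ker85}.
\end{itemize}

\subsection{Twist flows}\label{ss:twist}

Fix $X_0\in\T$. Let $\gamma$ be a simple closed geodesic on $X_0$, and let $o$ be a point of the universal cover lying on no lift of $\gamma$. For $\beta\in\Gamma$, let $(a_1,b_1),\dots,(a_k,b_k)$ be the lifts that cross the segment from $o$ to $\beta o$, in order, each oriented so that $\beta o$ is on its right. The \emph{twist flow}~\cite{Gol} is
\begin{equation}\label{eq:twist}
\rho_t(\beta)=e^{tH_{a_1b_1}}\cdots e^{tH_{a_kb_k}}\rho(\beta).
\end{equation}
It is a $G$--equivariant flow on $\Rep$, and we call its generator $E_\gamma$ a \emph{twist field}. We allow all base points $o$; changing $o$ changes $E_\gamma$ by an infinitesimal conjugation. For $\PSL_2(\R)$ the flow is the left earthquake along $\gamma$.

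Embed $\Rep$ in $G^{2g}$ using generators of $\Gamma$. The flags in \eqref{eq:twist} are attracting and repelling flags of words in the generators. Hence $E_\gamma$ extends to an analytic vector field on a neighbourhood of $\Rep$. By the orbit theorem~\cite{Sus}, the orbits of the group generated by all twist flows are immersed analytic submanifolds of $G^{2g}$, to which all twist fields are tangent. We call them \emph{twist orbits}.

An \emph{analytic family} is an analytic map from a manifold $N$ to $G^{2g}$ with image in $\Rep$. A function on $\Rep$, or on $\Rep\times\T$, is \emph{regular} if it is $G$--invariant and its pullback to $N$, or to $N\times\T$, is smooth for every analytic family. Derivatives of regular functions along $\T$ and along twist fields are regular. An \emph{admissible field} is a locally finite sum $\sum f_jE_j$ of twist fields with regular coefficients.

\begin{lem}\label{lem:ode}
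Regular functions are continuous. An admissible field has a unique maximal integral curve in $\Rep$ through each point. The resulting local flow is $G$--equivariant and continuous, also jointly in the parameters of a finite-dimensional linear family of fields.
\end{lem}

\begin{proof}
A closed subanalytic set is the image of a proper analytic map from a manifold \cite[Theorem 0.1]{BM}. Such a map onto $\Rep$ is a quotient map, as is its product with $\T$. This proves the first claim.

An admissible field $W=\sum f_jE_j$ is smooth on each twist orbit, so integral curves exist. Any integral curve $\rho(t)$ locally solves the equation $\dot z=\sum f_j(\rho(t))E_j(z)$, which is Lipschitz in $z\in G^{2g}$. This equation can also be solved inside the twist orbit. So $\rho(t)$ is an integral curve of the smooth field on that orbit, and is therefore unique. Since $W$ is continuous, an integral curve extends for as long as it remains in a compact subset of $\Rep$. Equivariance follows from uniqueness, and continuous dependence from uniqueness and the Arzel\`a--Ascoli theorem.
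\end{proof}

\section{The cosine of a crossing}\label{sec:cos}

This section contains all the Lie theory of the paper. For $\rho\in\Rep$ and crossing geodesics $(a,b)$ and $(x,y)$, define
\[
c(x,y)=c_{ab}(x,y)=\frac{\ip{H_{ab}\hat x}{\hat y}}{\ip{\hat x}{\hat y}} .
\]
Then $c_{ba}(y,x)=c_{ab}(x,y)$. For $\PSL_2(\R)$ this is the cosine of the crossing angle.

\begin{pro}\label{pro:cos}
There is a constant $C_G$ such that for all $\rho\in\Rep$ and all cyclically ordered $y_1,y_0,a,x_0,x_1,b$ in $\partial\Gamma$,
\begin{enumerate}
\item[(i)] $|c(x_0,y_0)|\le C_G$ and $c(x_0,y_1)\le c(x_0,y_0)\le c(x_1,y_0)$;
\item[(ii)] $0\le[x_0,x_1;y_0,y_1]\le C_G\,\bigl(c(x_1,y_0)-c(x_0,y_1)\bigr)\,[a,b;y_0,y_1]$.
\end{enumerate}
\end{pro}

We will join the given flags by piecewise smooth paths $x_s$ and $y_t$, for $s,t\in[0,1]$. Regard $c$ and $K$ as functions of $(s,t)$ and put $\psi(t)=\log\bigl(K(a,y_t)/K(b,y_t)\bigr)$. A dot denotes the derivative of a function of one variable. It suffices to find paths with
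\begin{equation}\label{eq:inf}
|c|\le C_G,\qquad \partial_sc\ge0\ge\partial_tc,\qquad\dot\psi\ge0,\qquad
|\partial_s\partial_t\log K|\le C_G\,\dot\psi\,\partial_sc .
\end{equation}
Indeed, (i) is then immediate. Next, $[a,b;y_0,y_1]=\psi(1)-\psi(0)\ge0$. Since $y_1,y_0,a,b$ is an arbitrary cyclically ordered quadruple, this is the first inequality of (ii). The second follows by integrating the last part of \eqref{eq:inf}, because $c(x_1,y_t)-c(x_0,y_t)\le c(x_1,y_0)-c(x_0,y_1)$.

If $K$ is a product of two pairings, then $c$, $\psi$ and $\log K$ are the corresponding sums. It is then enough to prove \eqref{eq:inf} for each factor.

\subsection{Hermitian groups}

A maximal representation preserves a maximal subdomain of tube type, and its boundary map is a monotone map to the Shilov boundary of that subdomain~\cite{BIW10}. Write the subdomain as $J+i\Omega$, where $J$ is a simple Euclidean Jordan algebra of rank $r$ with open cone $\Omega$ and trace form $(\cdot\,|\,\cdot)$; see \cite{FK}. Arrange that $a=0$ and $b=\infty$. Monotonicity means that, up to a common sign which is immaterial, the other four flags are $x_0,x_1,-y_0,-y_1$, where $x_0$, $x_1-x_0$, $y_0$ and $y_1-y_0$ lie in $\Omega$. Let $x_s$ and $y_t$ be the straight segments.

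For $z\in J$ let $\hat z$ be the image of $\hat 0$ under translation by $z$. Then $K(\infty,z)$ is constant and $K(z,w)$ depends only on $z-w$. On $\Omega$ it is a relative invariant of the connected automorphism group of $\Omega$, and it vanishes at $0$. So after scaling, $K(z,w)=\det(z-w)^\kappa$ for $z-w\in\Omega$, with $\kappa>0$ depending only on $G$. Up to a constant change of speed, $H_{ab}$ generates the dilations $z\mapsto e^\tau z$. By invariance of the form, these act by $\hat z\mapsto e^{-\kappa r\tau/2}\widehat{e^\tau z}$.

Put $z=(x_s+y_t)^{-1}$. Then
\[
c=\kappa\,(x_s\,|\,z)-\tfrac12\kappa r=\tfrac12\kappa r-\kappa\,(y_t\,|\,z),
\]
so $|c|\le\kappa r/2$. The derivative of inversion at $x_s+y_t$ is $-P(z)$, where the quadratic representation $P(z)$ preserves $\Omega$. Hence
\begin{align*}
\partial_sc&=\kappa\,(y\,|\,P(z)\dot x), & \partial_tc&=-\kappa\,(x\,|\,P(z)\dot y),\\
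\partial_s\partial_t\log K&=-\kappa\,(\dot y\,|\,P(z)\dot x), & \dot\psi&=\kappa\,(y^{-1}\,|\,\dot y).
\end{align*}
The signs in \eqref{eq:inf} follow from the self-duality of $\Omega$. The largest eigenvalue of an element of $\overline\Omega$ is at most its trace. Applied to $P(y^{-1/2})\dot y$, this shows that $\dot\psi\,y-\kappa\dot y\in\overline\Omega$. Therefore $|\partial_s\partial_t\log K|\le\kappa^{-1}\dot\psi\,\partial_sc$.

\subsection{Linear groups}\label{ss:lin}

In case (L) we work in $\R^n$, with a basis in which $a$ is the flag $\langle e_1\rangle\subset\langle e_1,e_2\rangle\subset\cdots$ and $b$ is the opposite flag. Positivity means that the basis can be chosen so that
\begin{equation}\label{eq:pos}
x_0=u_0a,\qquad x_1=u_0wa,\qquad y_0=v_0^{-1}a,\qquad y_1=(w'v_0)^{-1}a,
\end{equation}
where $u_0,v_0,w,w'$ are totally positive lower unitriangular matrices. Write $w$ and $w'$ as products of elementary nonnegative matrices, and switch on the factors one at a time. This gives paths $x_s=u_sa$ and $y_t=v_t^{-1}a$ such that $u_s^{-1}u_{s'}$ and $v_{t'}v_t^{-1}$ are totally nonnegative for $s<s'$ and $t<t'$.

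The pairing has two factors, which are exchanged by duality. So we may let $K$ denote the value of the covector of $y_t$ on the vector of $x_s$. Then $K=\sum_jK_j$ with $K_j=(v_t)_{nj}(u_s)_{j1}>0$. Put
\[
\theta_j=K_j/K,\qquad A_j=\partial_s\log K_j,\qquad B_j=\partial_t\log K_j .
\]
Up to an additive constant $c=\sum j\theta_j$, so $c$ is bounded. Differentiating gives
\begin{equation}\label{eq:cov}
\begin{gathered}
\partial_sc=\sum_{j<k}\theta_j\theta_k(k-j)(A_k-A_j),\qquad
\partial_tc=\sum_{j<k}\theta_j\theta_k(k-j)(B_k-B_j),\\
\partial_s\partial_t\log K=\sum_{j<k}\theta_j\theta_k(A_k-A_j)(B_k-B_j)+T,\qquad T=\sum_j\theta_j\,\partial_tA_j .
\end{gathered}
\end{equation}
For totally nonnegative $u$ and $w$, the matrix with columns $ue_1$, $uwe_1$ has nonnegative $2\times2$ minors. Hence $A_j$ is nondecreasing in $j$. In the same way $B_j$ is nonincreasing, and its total drop is $\dot\psi$. The signs in \eqref{eq:inf} follow, and
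\begin{equation}\label{eq:T}
|\partial_s\partial_t\log K|\le\dot\psi\,\partial_sc+|T| .
\end{equation}
In the present case $T=0$, so \eqref{eq:inf} holds.

\subsection{Orthogonal groups}

In case (O) it suffices to treat the pairing of $\R^{p,q}$. Put $m=p-1\ge2$. The eigenspaces of $H_{ab}$ are lines $V_j=\R e_j$ for $0<|j|\le m$, normalised by $\ip{e_j}{e_{-j}}=(-1)^j$, and a space $V_0$ of signature $(1,q-p+1)$. The lines of $a$ and $b$ are $V_{-m}$ and $V_m$. We write $x^j\in\R$ and $x^0\in V_0$ for the components of a vector $x$. Let $\mathcal C\subset V_0$ be the closed future cone. Define elements of $\mathfrak{so}(p,q)$, zero on the eigenspaces not mentioned, by
\begin{align*}
N_k&:\ e_{-k-1}\mapsto e_{-k},\quad e_k\mapsto e_{k+1} &&(1\le k<m),\\
N_z&:\ e_{-1}\mapsto z,\quad V_0\ni f\mapsto\ip fz\,e_1 &&(z\in\mathcal C).
\end{align*}
The exponentials of their nonnegative multiples generate a semigroup $U_{\ge0}$, whose interior in the unipotent radical of $b$ is $U_{>0}$. Positivity means that, for suitable choices of signs, \eqref{eq:pos} holds with $u_0,v_0,w,w'\in U_{>0}$ \cite{GW,BP}.

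Form paths $u_s$ and $v_t$ as before, and let $D=(-1)^{H_{ab}}$. The map $v\mapsto Dv^{-1}D$ reverses words in the generators. Thus the lines of our flags are spanned by $x_s=u_se_{-m}$ and $Dy_t$, where $y_t=Dv_t^{-1}De_{-m}$ is a path of exactly the same kind as $x_s$. We get
\[
K=\sum_jK_j,\qquad K_j=x^jy^{-j}\quad(j\ne0),\qquad K_0=\ip{x^0}{y^0}.
\]

\begin{lem}\label{lem:orth}
Let $x=ue_{-m}$ and $\bar x=uwe_{-m}$, where $u\in U_{>0}$ and $w\in U_{\ge0}$.
\begin{enumerate}
\item[(i)] The numbers $x^j$ are positive, $x^0$ is in the interior of $\mathcal C$, and $\ip{x^0}{x^0}\le2x^1x^{-1}$.
\item[(ii)] For $f$ in the interior of $\mathcal C$, put $r_j=\bar x^j/x^j$ for $j\neq0$ and $r_0=\ip{\bar x^0}f/\ip{x^0}f$. Then $r_{-m}\le\dots\le r_m$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The generators preserve the cone given by $x^j\ge0$ and $x^0\in\mathcal C$. Let $N=N_z+\sum N_k$ with $z$ timelike. Since $U_{>0}$ is open, $u\in e^{\eps N}U_{>0}$ for some $\eps>0$. So $x-e^{\eps N}e_{-m}$ lies in this cone, and $e^{\eps N}e_{-m}$ lies in its interior. The function $\ip{x^0}{x^0}-2x^1x^{-1}$ vanishes at $e_{-m}$. On the cone it does not increase under $e^{sN_1}$ for $s\ge0$, and it is invariant under the other generators.

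(ii) The map $x\mapsto(x^{-m},\dots,x^{-1},\ip{x^0}f)$ intertwines the generators of $U_{\ge0}$ with elementary nonnegative matrices. The argument with minors in \S\ref{ss:lin} gives $r_{-m}\le\dots\le r_0$. For the other inequalities we may assume $w\in U_{>0}$, by continuity. The reversed quadruple $(b,uwa,ua,a)$ is positive. A similitude putting it in standard form takes $V_j$ to $V_{-j}$ and $\mathcal C$ to $\pm\mathcal C$. The inequalities already proved, applied to the image, read $1/r_m\le\dots\le1/r_0$.
\end{proof}

By the lemma, \eqref{eq:cov}, \eqref{eq:T} and the first three parts of \eqref{eq:inf} hold as before. However, $A_0$ now depends on $t$. Put
\[
z=\dot x^0-A_0x^0,\qquad\delta_+=A_1-A_0,\qquad\delta_-=A_0-A_{-1}.
\]
Then $z\perp y^0$ and $KT=\ip z{\dot y^0}$. Since $f$ is arbitrary in Lemma~\ref{lem:orth}(ii), the four vectors
\begin{equation}\label{eq:four}
z+\delta_-x^0,\qquad\delta_+x^0-z,\qquad\dot y^0-B_1y^0,\qquad B_{-1}y^0-\dot y^0
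\end{equation}
lie in $\mathcal C$. We bound $T$ in two ways.

First, $\dot y^0-B_0y^0$ is orthogonal to $x^0$, and lies between $-\dot\psi y^0$ and $\dot\psi y^0$ in the order defined by $\mathcal C$. Its pairings with the first two vectors in \eqref{eq:four} are $\pm KT$. Hence
\begin{equation}\label{eq:b1}
|T|\le\dot\psi\,\theta_0\min(\delta_+,\delta_-).
\end{equation}

Second, suppose that $w+\alpha e$ and $\beta e-w$ lie in $\mathcal C$, with $\alpha,\beta\ge0$. Adding $\beta$ times the square of the first vector to $\alpha$ times the square of the second gives $-\ip ww\le\alpha\beta\ip ee$. (If $\alpha=\beta=0$, then $w=0$.) Let $z'$ be the component of $\dot y^0$ orthogonal to $y^0$. From \eqref{eq:four} and Lemma~\ref{lem:orth}(i) we obtain
\[
-\ip zz\le2\delta_+\delta_-\,x^1x^{-1},\qquad-\ip{z'}{z'}\le\tfrac12\dot\psi^2\,y^1y^{-1}.
\]
The form is negative definite on the orthogonal complement of $y^0$ in $V_0$, and $KT=\ip z{z'}$. By the Cauchy--Schwarz inequality,
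\begin{equation}\label{eq:b2}
|T|\le\dot\psi\sqrt{\delta_+\delta_-\theta_1\theta_{-1}}\le\dot\psi\,(\theta_1\delta_++\theta_{-1}\delta_-).
\end{equation}

By \eqref{eq:cov}, $\partial_sc\ge\theta_0\sum_k\theta_k|A_k-A_0|$. So \eqref{eq:b1} gives $(1-\theta_0)|T|\le\dot\psi\,\partial_sc$, and \eqref{eq:b2} gives $\theta_0|T|\le\dot\psi\,\partial_sc$. Together with \eqref{eq:T} this proves \eqref{eq:inf}, and the proof of Proposition~\ref{pro:cos} is complete. \qed

\section{The projection to Teichm\"uller space}\label{sec:proj}

We define the projection (\S\ref{ss:def}) and estimate its response to a twist (\S\ref{ss:est}). In this section $Q$ is a compact subset of $\T$.

\subsection{The shortest hyperbolic structure}\label{ss:def}

By Proposition~\ref{pro:cos}(ii), the cross ratio $[x_0,x_1;y_0,y_1]$ is a nonnegative function of the box of geodesics $[x_0,x_1]\times[y_0,y_1]$. It is also continuous, additive and invariant. As in \cite{MZ}, it is therefore the mass of the box for a geodesic current $\mu_\rho$, and $i(\mu_\rho,\beta)=\ell_\rho(\beta)$ for all $\beta\in\Gamma$. Put
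\[
F(\rho,X)=\ell_X(\mu_\rho)=i(\mu_\rho,L_X).
\]
Closed geodesics on $X$ equidistribute to $L_X$. So $F$ is a constant multiple of the limit, as $L\to\infty$, of the average of $\ell_\rho(\beta)/\ell_X(\beta)$ over the closed geodesics with $\ell_X(\beta)\le L$. Bridgeman, Canary, Labourie and Sambarino~\cite{BCLS} prove that this limit is jointly analytic on analytic families of pairs of projective Anosov representations. In particular, $F$ is regular.

The Anosov property gives $\ell_\rho\ge\eps\,\ell_{X_0}$ for some $\eps>0$. Hence $F(\rho,X)\ge\eps\,\ell_{X_0}(L_X)$, and $F(\rho,\cdot)$ is proper. By (T2) it has a unique critical point, which is a nondegenerate minimum. Define
\[
\Pi(\rho)=\text{the point at which }F(\rho,\cdot)\text{ is minimal},\qquad\Phi(\rho)=F(\rho,\Pi(\rho)).
\]
By the implicit function theorem, $\Pi$ and $\Phi$ are analytic on analytic families. The induced map $\Pi\colon\X\to\T$ is $\Mod(S)$--equivariant. If $\rho$ is Fuchsian with underlying hyperbolic structure $X$, then $\mu_\rho$ is a multiple of $L_X$, and $\Pi(\rho)=X$ by \cite[Theorem 19]{Bon}.

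\begin{lem}\label{lem:proper}
For each $L>0$, the set of $\rho$ with $\Pi(\rho)\in Q$ and $\Phi(\rho)\le L$ lies in the $G$--orbit of a compact subset of $\Rep$.
\end{lem}

\begin{proof}
The currents $\mu_\rho$ lie in a compact set, so each $\ell_\rho(\beta)$ is bounded. A sequence in $\Hom(\Gamma,G)$ along which every element has bounded translation length is bounded up to conjugation~\cite{Par}. Finally, $\Rep$ is closed.
\end{proof}

Let $\gamma$ be a simple closed curve with axis $(a,b)$. Let $\mathcal A_\gamma$ be the quotient by $\langle\gamma\rangle$ of the set of geodesics $(x,y)$ with $x$ to the right of the axis and $y$ to the left. The cosine $c=c_{ab}$ is a bounded continuous function on $\mathcal A_\gamma$. A current $\nu$ induces a measure on $\mathcal A_\gamma$ of total mass $i(\nu,\gamma)$. The next lemma is a form of the cosine formula of Kerckhoff, Wolpert and Goldman.

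\begin{lem}\label{lem:first}
We have $E_\gamma F(\rho,X)=2\int_{\mathcal A_\gamma}c\,dL_X$. In particular $|E_\gamma F(\rho,X)|\le2C_G\,\ell_X(\gamma)$.
\end{lem}

\begin{proof}
If $\beta$ does not cross $\gamma$, its length is constant along the flow. Otherwise choose $o$ on the axis $(\beta^-,\beta^+)$ of $\beta$. The formula for the derivative of a simple eigenvalue, applied to \eqref{eq:twist}, shows that $\ell_{\rho_t}(\beta)$ has derivative $2\sum_jc_{a_jb_j}(\beta^+,\beta^-)$ at $t=0$. Hence
\[
i(\mu_{\rho_t},\nu)-i(\mu_\rho,\nu)=2\int_0^t\!\int_{\mathcal A_\gamma}c^{\rho_{t'}}\,d\nu\,dt'
\]
for weighted closed curves $\nu$. Let $\nu$ tend to $L_X$. The measures on $\mathcal A_\gamma$ converge vaguely and their total masses converge, so integrals of bounded continuous functions converge. The identity therefore holds for $L_X$. Now differentiate, using that boundary maps vary continuously with the representation.
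\end{proof}

\subsection{A uniform estimate}\label{ss:est}

Suppose that $X=\Pi(\rho)\in Q$, and write $\ell=\ell_X(\gamma)$. Uniformise $X$ by the upper half-plane so that $(a,b)=(0,\infty)$, and give the geodesic $(e^u,-e^v)$ the coordinates $(u,v)$. Then $\mathcal A_\gamma$ is the quotient of $\R^2$ by the translation $(\ell,\ell)$, and
\[
dL_X=\frac{du\,dv}{4\cosh^2\frac{u-v}2}.
\]
By Proposition~\ref{pro:cos}(i), $c(u,v)$ is nondecreasing in $u$ and nonincreasing in $v$. We first show that it varies by a definite amount near every point of $\gamma$.

\begin{lem}\label{lem:osc}
There are $R,\eta>0$, depending only on $Q$ and $G$, such that for all $w\in\R$,
\[
c(w+R,w-R)-c(w-R,w+R)\ge\eta .
\]
\end{lem}

\begin{proof}
Let $\mu=\mu_\rho/\Phi(\rho)$, so that $\ell_X(\mu)=1$. The box $[w-R,w+R]^2$ depends only on the unit tangent vector $\xi$ of the axis at $ie^w$; call it $B_R(\xi)$. We claim that $\mu(B_R(\xi))\ge1/R$ for some $R$ depending only on $Q$ and $G$.

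If not, there are $X_n,\mu_n,\xi_n$ as above with $\mu_n(B_n(\xi_n))<1/n$. Pass to a subsequence converging to $X_\infty,\mu_\infty,\xi_\infty$. Then $\mu_\infty\ne0$, and by (T1) and (T2) its length has a unique minimum at $X_\infty$. The complete geodesic tangent to $\xi_\infty$ is simple. The interior of every $B_R(\xi_\infty)$ has mass zero, so no geodesic in the support of $\mu_\infty$ crosses this geodesic or its closure. The closure is a geodesic lamination, and so contains the support of a measured lamination $\lambda\ne0$. As $i(\mu_\infty,\lambda)=0$, the length of $\mu_\infty$ is constant along the earthquake path of $\lambda$. This contradiction proves the claim.

The geodesics with $|v-w|\le R$ pass within bounded distance of $ie^w$. Since $\ell_X(\mu)=1$ and $X\in Q$, their total mass is at most a constant $C(Q,R)$. Proposition~\ref{pro:cos}(ii) now gives the lemma with $1/\eta=R\,C_G\,C(Q,R)$.
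\end{proof}

Fix these $R$ and $\eta$. Let $n(w)\ge1$ be the largest $n$ such that, on each side of the axis, at least $n-1$ other lifts of $\gamma$ have one endpoint of modulus at most $e^{w-R-3}$ and one of modulus at least $e^{w+R+3}$.

\begin{lem}\label{lem:strands}
There is $\eps=\eps(Q,R)>0$ with $\int_0^\ell n(w)\,dw\ge\eps\ell^2$.
\end{lem}

\begin{proof}
Choose $\delta>0$ small enough for three conditions to hold. Discs of radius $2\delta$ embed in each $X\in Q$. Among three disjoint geodesics meeting a disc of radius $\delta$, one separates the other two. A geodesic disjoint from the axis and passing within $3\delta$ of $ie^w$ has endpoints as in the definition of $n(w)$.

Cover $X$ by $N=N(Q,\delta)$ discs of radius $\delta$. One of them contains length at least $\ell/N$ of $\gamma$, so a lift of it meets $k\ge\ell/(2\delta N)$ lifts of $\gamma$. These are linearly ordered. The $j$th crosses the concentric disc of radius $2\delta$ in a segment of length at least $2\delta$, along which $n\ge\min(j,k+1-j)$. The segments project to disjoint arcs of $\gamma$. So the integral is at least $\delta k^2/2$.
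\end{proof}

Write $d_X$ for the differential along $\T$, and define
\[
M_\gamma(\rho)=\frac1{\ell_X(\gamma)}\,d_X(E_\gamma F)(\rho,X)\in T_X^*\T,\qquad X=\Pi(\rho).
\]

\begin{pro}\label{pro:mixed}
There is $\eps>0$, depending only on $Q$ and $G$, such that $M_\gamma(\rho)(\tau_\gamma)\le-\eps\,\ell_X(\gamma)$ for every $\rho$ with $X=\Pi(\rho)\in Q$ and every simple closed curve $\gamma$.
\end{pro}

\begin{proof}
Let $X_s$, $s\ge0$, be the left earthquake path along $\gamma$, and let $h_s$ be its boundary homeomorphism. Normalise it so that the regions adjacent to the axis are translated by $s/2$ on the right and by $-s/2$ on the left.

Consider a lift of $\gamma$ on the right, with endpoints $e^{u_1}<e^{u_2}$. The unit speed translation along it, towards $e^{u_2}$, moves $u\in(u_1,u_2)$ with velocity
\begin{equation}\label{eq:vel}
\frac{(e^u-e^{u_1})(e^{u_2}-e^u)}{e^u(e^{u_2}-e^{u_1})}\ \ge\ (1-e^{u_1-u})(1-e^{u-u_2})\ >0 .
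\end{equation}
Extend its time $s$ map by the identity outside $(u_1,u_2)$. On the dense set of endpoints of lifts, $h_s$ is a finite composition of these maps, followed by the shift by $s/2$. Each factor is increasing and moves points forwards, so omitting factors gives a lower bound for $h_s$. In particular $h_s(u)\ge u$. For the lifts counted by $n(w)$, the velocity \eqref{eq:vel} exceeds $1/3$ when $|u-w|\le R+2$. Thus, for fixed $w$ and small $s$, we have $h_s(u)\ge u+s\,n(w)/3$ on that interval. By symmetry $h_s(v)\le v$ everywhere, and $h_s(v)\le v-s\,n(w)/3$ for $|v-w|\le R+2$.

The current $L_{X_s}$ is the pullback of Liouville measure by $h_s$. By Lemma~\ref{lem:first},
\[
E_\gamma F(\rho,X)-E_\gamma F(\rho,X_s)=2\int_{\mathcal A_\gamma}f_s\,dL_X,\qquad
f_s(u,v)=c(u,v)-c(h_s^{-1}u,h_s^{-1}v)\ge0 .
\]
Put $w_\pm=w\pm(R+1)$ and $I_w=[w_-,w_+]$. The Liouville density is bounded below on the squares $I_w^2$. By Fubini's theorem, there is $\eps_1=\eps_1(R)>0$ with
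\[
2\int_{\mathcal A_\gamma}f_s\,dL_X\ge\eps_1\int_0^\ell\!\iint_{I_w^2}f_s\,du\,dv\,dw .
\]
For fixed $w$ and small $s$ we have $f_s\ge c(u,v)-c(u-h,v+h)$ on $I_w^2$, where $h=s\,n(w)/3$. As $h\to0$, the integral of the right hand side over $I_w^2$, divided by $h$, tends to
\[
\int_{I_w}\bigl(c(w_+,v)-c(w_-,v)\bigr)dv+\int_{I_w}\bigl(c(u,w_-)-c(u,w_+)\bigr)du .
\]
Both integrands are nonnegative. On $[w_-,w_-+1]$ the first is at least $c(w+R,w-R)-c(w_-,w_-)$, and the second is at least $c(w_-,w_-)-c(w-R,w+R)$. By Lemma~\ref{lem:osc} the sum of the integrals is at least $\eta$. Fatou's lemma now gives
\[
-\ell\,M_\gamma(\rho)(\tau_\gamma)\ge\frac{\eps_1\eta}3\int_0^\ell n(w)\,dw,
\]
and Lemma~\ref{lem:strands} finishes the proof.
\end{proof}

\begin{cor}\label{cor:ball}
Fix a Riemannian metric on $\T$. There is $\eps>0$ such that, whenever $X=\Pi(\rho)\in Q$, the convex hull of finitely many of the covectors $\pm M_\gamma(\rho)$ contains the ball of radius $\eps$ in $T^*_X\T$.
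\end{cor}

\begin{proof}
Fix $\rho$. The number of lifts of $\gamma$ crossing a fixed segment is $O(\ell_X(\gamma))$, and $H_{ab}$ is bounded on the geodesics that meet the segment. By \eqref{eq:twist}, used with a base point on no simple closed geodesic, the vectors $E_\gamma(\rho)/\ell_X(\gamma)$ are bounded. They are tangent to the twist orbit of $\rho$, on which $F$ is smooth. So the covectors $M_\gamma(\rho)$ are bounded, by a constant that may depend on $\rho$.

Let $\mathbf v\in T_X\T$ be a unit vector. By (T3), $\mathbf v=\tau_\lambda$ with $\ell_X(\lambda)\ge\eps_0(Q)>0$. Choose simple closed curves with $\gamma_n/\ell_X(\gamma_n)\to\lambda/\ell_X(\lambda)$. Proposition~\ref{pro:mixed} and the boundedness just proved give $\liminf|M_{\gamma_n}(\rho)(\mathbf v)|\ge\eps_0\eps_1$, where $\eps_1$ is the constant of that proposition. By the separation theorem, the convex hull of all $\pm M_\gamma(\rho)$ contains the open ball of radius $\eps_0\eps_1$. Finitely many of them suffice for the ball of half that radius.
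\end{proof}

\section{The fibration of moduli space}\label{sec:fib}

We now lift vector fields from $\T$ to $\Rep$ and integrate them. By Wolf's harmonic map coordinates~\cite{Wolf89}, we may identify $\T$ diffeomorphically with $\R^d$, $d=6g-6$, so that $X_0$ is the origin and the isometries of $X_0$ act linearly. A \emph{tame lift} of $\mathbf v\in\R^d$ is an admissible field $W$ such that
\[
W\Pi=\mathbf v\qquad\text{and}\qquad|W\Phi|\le(C\circ\Pi)\,\Phi
\]
for some continuous function $C$ on $\T$. A linear combination of tame lifts is a tame lift of the corresponding combination of vectors.

\begin{lem}\label{lem:lift}
Every $\mathbf v\in\R^d$ has a tame lift, and every tame lift is complete.
\end{lem}

\begin{proof}
Differentiate the identity $d_XF(\rho,\Pi(\rho))=0$ along $E_\gamma$. With $X=\Pi(\rho)$ and the Hessian taken in $X$, this gives
\[
\ell_X(\gamma)M_\gamma+\Hess F(E_\gamma\Pi,\cdot)=0 .
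\]
So a field $W=\sum a_\gamma E_\gamma/\ell_X(\gamma)$ satisfies $W\Pi=\mathbf v$ exactly when
\begin{equation}\label{eq:solve}
\sum a_\gamma M_\gamma=\omega,\qquad\text{where }\omega=-\Hess F(\mathbf v,\cdot).
\end{equation}
Since $d_XF=0$ at $\Pi(\rho)$, Lemma~\ref{lem:first} gives $|W\Phi|\le2C_G\sum|a_\gamma|$.

By (T1) and the compactness of the set of currents of length one, $|\omega|/\Phi$ is bounded over compact subsets of $\T$. Triangulate the boundary of the polytope in Corollary~\ref{cor:ball} without adding vertices. Then $\omega$ lies in the cone over one of the simplices. Consequently there is a continuous function $C$ on $\T$ with the following property. For each $\rho$ there are $d$ curves whose covectors $M_\gamma(\rho)$ form a basis, and for which the solution of \eqref{eq:solve} satisfies $\sum|a_\gamma|<C(\Pi(\rho))\Phi(\rho)$.

For a given $d$--tuple of curves, this is an open condition on the value of the regular map $(M_{\gamma_1},\dots,M_{\gamma_d},\omega,\Pi,\Phi)$, which takes values in a Euclidean space. Pull back countably many bump functions, compactly supported in these open sets and covering them. We obtain regular functions $\phi_1,\phi_2,\ldots\ge0$ on $\Rep$ with no common zero, each with a solution of \eqref{eq:solve} near its support. Choose a smooth $\chi\ge0$ with $\chi(0)=1$ that vanishes on $[1,\infty)$. The functions $\phi_k\prod_{j<k}\chi(k\phi_j)$ form a locally finite family with positive sum. Normalise them to a partition of unity and use it to combine the local solutions. The result is a tame lift.

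Now follow an integral curve of any tame lift for a bounded time. Then $\Pi$ stays in a compact segment, and $\Phi$ is bounded by Gr\"onwall's inequality. By Lemma~\ref{lem:proper}, the curve stays in the $G$--orbit of a compact set. By Lemma~\ref{lem:ode}, the flow exists for a uniform positive time on such a set. Hence the curve extends.
\end{proof}

\begin{thm}\label{thm:main}
In each of the cases \textup{(H)}, \textup{(O)} and \textup{(L)}, the $\Mod(S)$--equivariant map $\Pi\colon\X\to\T$ is a fibre bundle. More precisely, let $X_0\in\T$ have stabiliser $\Lambda<\Mod(S)$, and let $\Y=\Pi^{-1}(X_0)\subset\X$. There is a $\Lambda$--equivariant homeomorphism
\[
\Psi\colon\T\times\Y\to\X\qquad\text{with}\qquad\Pi(\Psi(X,y))=X .
\]
It lifts to a $G$--equivariant trivialisation of $\Rep\to\T$, which is a diffeomorphism on the set of representations with finite centraliser.
\end{thm}

\begin{proof}
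Choose tame lifts of a basis of $\R^d$ and extend linearly to a family $W_{\mathbf v}$. Let $\widehat\Gamma$ be the group of all lifts to the universal cover of the isometries in $\Lambda$. It acts on $\Gamma$ by conjugation, and hence on $\Rep$. This action permutes the twist fields, preserves $\Phi$, and covers the linear action of $\Lambda=\widehat\Gamma/\Gamma$ on $\R^d$. It therefore takes tame lifts to tame lifts.

Replace $W_{\mathbf v}$ by the average of the fields $\alpha_*W_{\alpha^{-1}\mathbf v}$, where $\alpha$ runs through coset representatives of $\Gamma$ in $\widehat\Gamma$. An element of $\Gamma$ fixes regular functions and changes only the base points of twist fields. So for every $\alpha\in\widehat\Gamma$, the fields $\alpha_*W_{\mathbf v}$ and $W_{\alpha\mathbf v}$ now differ by an infinitesimal conjugation, given by a continuous equivariant map $\zeta\colon\Rep\to\mathfrak g$. Two such fields induce the same flow on $\X$. Indeed, an integral curve $\rho(t)$ of one becomes an integral curve of the other after conjugation by the solution of $g^{-1}\dot g=\zeta(\rho(t))$, $g(0)=1$.

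Let $\varphi_{\mathbf v}$ be the time one map of $W_{\mathbf v}$, which exists by Lemma~\ref{lem:lift}. It is $G$--equivariant, it satisfies $\Pi\circ\varphi_{\mathbf v}=\Pi+\mathbf v$, and its inverse is $\varphi_{-\mathbf v}$. For $\Pi(\rho)=0$ put $\Psi(\mathbf v,\rho)=\varphi_{\mathbf v}(\rho)$. The inverse of $\Psi$ is $\rho\mapsto(\Pi(\rho),\varphi_{-\Pi(\rho)}(\rho))$, and both maps are continuous by Lemma~\ref{lem:ode}. They descend to the quotients by $G$, where they are $\Lambda$--equivariant by the previous paragraph.

Being $G$--equivariant, the flows preserve centralisers. The representations with finite centraliser form an analytic manifold, on which $\Pi$ and the fields $W_{\mathbf v}$ are smooth. This proves the last claim.
\end{proof}

\begin{cor}
The map $\X/\Mod(S)\to\T/\Mod(S)$ is an orbifold fibre bundle over Riemann's moduli space. Near $[X_0]$ it has the form $(U\times\Y)/\Lambda\to U/\Lambda$, where $U$ is a ball about $X_0$. \qed
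\end{cor}

\section{Outitude for surfaces with boundary}\label{sec:out}

We extend Theorem~\ref{thm:main} by doubling (\S\ref{ss:double}) and then decompose moduli space (\S\ref{ss:cells}). Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$ and boundary curves $\partial_1,\dots,\partial_n$, where $n\ge1$. Let $S$ be its double. In case (H) we assume in this section that $G$ is of tube type.

\subsection{Doubling}\label{ss:double}

For transverse flags $a,b$ let $\sigma_{ab}=(-1)^{\operatorname{ad}H_{ab}}$. These involutions of $\mathfrak g$ are all conjugate under $G<\operatorname{Aut}(\mathfrak g)$, and $\sigma_{ab}$ commutes with the stabiliser of $(a,b)$. Call $h\in G$ \emph{proximal} if it has transverse repelling and attracting fixed points $a,b\in\Fl$, and write $\sigma(h)=\sigma_{ab}$. The group $\Gamma=\pi_1(S)$ has index two in
\[
\widehat\Gamma=\langle\,\pi_1(\Sigma),r_1,\dots,r_n\mid r_j^2,\ [r_j,\partial_j]\,\rangle .
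\]
A representation $\rho\colon\pi_1(\Sigma)\to G$ with proximal boundary holonomy extends to $\widehat\Gamma$ by $r_j\mapsto\sigma(\rho(\partial_j))$. The restriction of this extension to $\Gamma$ takes values in $G$, and is the \emph{double} $D\rho$. For Hitchin representations this construction is due to Labourie and McShane~\cite{LM}.

Let $\X(\Sigma)$ be the space of conjugacy classes of those $\rho$ with $D\rho\in\Rep$. In case (H) these are exactly the maximal representations with proximal boundary holonomy, because $\sigma_{ab}$ is antiholomorphic and the Toledo invariant is additive~\cite{BIW10}. Let $\T(\Sigma)$ be the Teichm\"uller space of hyperbolic structures with geodesic boundary. It is the fixed set in $\T(S)$ of the reflection of $S$.

\begin{thm}\label{thm:bdry}
The formula $\Pi(\rho)=\Pi(D\rho)$ defines a $\Mod(\Sigma)$--equivariant map $\X(\Sigma)\to\T(\Sigma)$, and this map is a trivial fibre bundle.
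\end{thm}

\begin{proof}
Take $X_0\in\T(\Sigma)$, so that $\T(\Sigma)$ is a linear subspace of $\R^d$. Fix one involution $\sigma_0=\sigma_{ab}$, and define an involution of $\Hom(\Gamma,G)$ by $(\iota\rho)(\beta)=\sigma_0\rho(r_1\beta r_1)\sigma_0$. It takes each double to a conjugate of itself. So it preserves the components of $\Rep$ that contain doubles, and we restrict attention to those.

Since $\sigma_0$ is inner in the complexification of $G$, it preserves spectral radii. Hence $\iota$ preserves $\Phi$ and covers the reflection of $\T(S)$. In particular, $\Pi(D\rho)\in\T(\Sigma)$. Equivariance under $\Mod(\Sigma)$ follows by doubling mapping classes.

The involution $\iota$ permutes the twist fields up to sign. After averaging, we may assume that the tame lifts $W_{\mathbf v}$ with $\mathbf v\in\T(\Sigma)$ are $\iota$--invariant. Let $\rho_t$ be an integral curve starting at a double, and put $\sigma_1=\sigma(\rho_0(\partial_1))$. The flow commutes with $\iota$ and with $G$, so the identity $\rho_t(r_1\beta r_1)=\sigma_1\rho_t(\beta)\sigma_1$ holds for all $t$. Thus $\rho_t$ extends to $\widehat\Gamma$, continuously in $t$, by $r_1\mapsto\sigma_1$.

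The involution $\rho_t(r_j)$ commutes with $\rho_t(\partial_j)$, and hence with $\sigma(\rho_t(\partial_j))$. The product of these two involutions is a continuous path of elements of order at most two, starting at the identity. It is therefore constant, and $\rho_t$ is a double for all $t$. So the maps $\varphi_{\mathbf v}$ preserve the set of doubles, and they trivialise it as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\subsection{The decomposition}\label{ss:cells}

An \emph{ideal cell decomposition} $\Delta$ of $\Sigma$ is an isotopy class of systems of disjoint, pairwise non-isotopic essential arcs that cut $\Sigma$ into discs. A maximal one is an \emph{ideal triangulation}. It cuts each $X\in\T(\Sigma)$ into right-angled hexagons. Given an arc $e$ and an adjacent hexagon, consider the three sides on $\partial\Sigma$. Let $l_1,l_2$ be the lengths of those that meet $e$, and let $l_3$ be the length of the third. Define $l_1',l_2',l_3'$ likewise on the other side of $e$. For $\rho\in\X(\Sigma)$, measure these lengths in $\Pi(\rho)$ and define the \emph{outitude}
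\[
\Out_\rho(e)=\tfrac12(l_1+l_2-l_3)+\tfrac12(l_1'+l_2'-l_3').
\]
For an ideal cell decomposition $\Delta$, choose an ideal triangulation $\Delta'\supseteq\Delta$ and put
\[
\mathring{\mathcal C}(\Delta)=\{\rho\in\X(\Sigma)\mid\Out_\rho(e)>0\text{ for }e\in\Delta,\ \Out_\rho(e)=0\text{ for }e\in\Delta'\setminus\Delta\}.
\]

\begin{cor}
The sets $\mathring{\mathcal C}(\Delta)$ are independent of $\Delta'$ and form a $\Mod(\Sigma)$--invariant partition of $\X(\Sigma)$. The closure of $\mathring{\mathcal C}(\Delta)$ is the union of the $\mathring{\mathcal C}(\Delta'')$ with $\Delta''\subseteq\Delta$. If $\Y$ is a fibre of $\Pi$, there are homeomorphisms
\[
\mathring{\mathcal C}(\Delta)\cong\R_{>0}^\Delta\times\Y
\]
whose first component is the outitude, and whose second component is the restriction of a single continuous map $\X(\Sigma)\to\Y$.
\end{cor}

\begin{proof}
For $\T(\Sigma)$ itself, with $\Y$ a point, this is the cell decomposition theorem of Ushijima~\cite{Ush} and Luo~\cite{Luo}. Pull it back using Theorem~\ref{thm:bdry}.
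\end{proof}

The factor $\Y$ cannot be removed, since it carries the homotopy type and the singularities of $\X(\Sigma)$.

\end{document}
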